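\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rigidity and a priori estimates for the CR Yamabe equation]{Rigidity and a priori estimates for the CR Yamabe equation without conditions at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, in every dimension, the Heisenberg group is the only complete Sasakian manifold with nonnegative Tanaka--Webster Ricci curvature on which the critical sub-Laplace equation has a positive solution, and that this solution is a Jerison--Lee bubble. Nothing is assumed about energy, decay or volume growth. The result follows from a universal local estimate, proved with cutoff functions that are constant wherever the solution resembles a bubble. In the Heisenberg group, we also obtain a Harnack inequality of Schoen type and the exact blow-up rate at isolated singularities.
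\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec1}

Let $(M,\theta,J)$ be a connected Sasakian manifold of dimension $2n+1$ and $\Delta_bu:=-\Real u_{\alpha\ov\alpha}$ be its sub-Laplacian (our conventions are fixed in Section~\ref{Sec2}). We study the smooth positive solutions of
\begin{equation}\label{Eq}
4\Delta_bu=n^2u^{\frac{n+2}{n}}.
\end{equation}
In the Heisenberg group $\H^n=\C^n\times\R$, this is the CR Yamabe equation. It is solved by the bubbles
\begin{equation}\label{Bubble}
u(z,t)=\frac{\left(4\Imag\lambda-|\mu|^2\right)^{n/2}}{\left|t+\I|z|^2+\langle\mu,z\rangle+\lambda\right|^n},\qquad\mu\in\C^n,\ \lambda\in\C,\ |\mu|^2<4\Imag\lambda,
\end{equation}
and Jerison and Lee~\cite{JL} showed that there are no other solutions in $L^{2+2/n}(\H^n)$. Catino, Li, Monticelli and Roncoroni~\cite{CLMR} removed the integrability condition for $n=1$ and replaced it by a decay condition for $n\ge2$. Flynn and V\'etois~\cite{FV} needed only the bound $u\le C(|z|^2+|t|)^{-(n-2)/2}$, or an integral growth condition. The classification in $\H^n$ was completed in 2026 by J.~Li~\cite{Li} and, independently, by Li, Liu and Ma~\cite{LLM} (an approach by moving spheres was proposed by C.~Liu~\cite{Liu}).

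It was anticipated in~\cite{CLMR} that the classification should extend to Sasakian manifolds with nonnegative Ricci curvature. Catino, Monticelli, Roncoroni and Wang~\cite{CMRW} confirmed this for $n=1$. For $n\ge2$, they confirmed it under three additional hypotheses: balls of large radius $R$ have volume at most $CR^{2n+2}$, $u$ tends to zero at infinity, and $\int_{B_R\setminus B_{R/2}}u^{2+2/n}\le CR^\sigma$, where $\sigma<2$ if $n=2$ and $\sigma=2$ if $n\ge3$. Our main result dispenses with all three.

\begin{theorem}\label{Th1}
Let $n\ge1$ and $(M,\theta,J)$ be a complete Sasakian manifold of dimension $2n+1$ with nonnegative Tanaka--Webster Ricci curvature. If \eqref{Eq} has a positive solution $u$ in $M$, then there is a diffeomorphism from $M$ to $\H^n$ which carries $(\theta,J)$ to the standard structure and $u$ to a function of the form \eqref{Bubble}.
\end{theorem}

\begin{remark}
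The case $M=\H^n$ is the theorem of~\cite{Li,LLM}, which we do not use. The proof in~\cite{Li} relies on the conformal group and on exact Green identities involving the bubbles, and these are not available on a general manifold. For the Riemannian counterpart of the problem, see the discussion in~\cite{CMRW} and the recent preprint~\cite{Riem}.
\end{remark}

Theorem~\ref{Th1} is obtained by letting $R\to\infty$ in the following local estimate. Here $B_R(x)$ is a Carnot--Carath\'eodory ball, and $A$ is the nonnegative density in the Jerison--Lee identity, defined in \eqref{DefA}.

\begin{theorem}\label{Th2}
Let $M$ be as in Theorem~\ref{Th1} and $u$ be a positive solution of \eqref{Eq} in a ball $B_{2R}(x_0)$. Then
$$\int_{B_R(x_0)}A\le CR^{-2}$$
for some constant $C$ depending only on $n$.
\end{theorem}

In $\H^n$, we strengthen the classification in another direction, to pointwise estimates for local solutions. We write $|\xi|:=(|z|^4+t^2)^{1/4}$ for $\xi=(z,t)$ and $\cB_R:=\{|\xi|<R\}$.

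\begin{theorem}\label{Th3}
Let $n\ge1$ and $u$ be a positive solution of \eqref{Eq} in $\cB_{3R}\subset\H^n$. Then
$$\sup_{\cB_R}u\cdot\inf_{\cB_{2R}}u\le CR^{-2n}$$
for some constant $C$ depending only on $n$.
\end{theorem}

\begin{theorem}\label{Th4}
Let $n\ge1$ and $u$ be a positive solution of \eqref{Eq} in $\cB_1\setminus\{0\}\subset\H^n$. Then either $u$ extends smoothly to $\cB_1$, or there is a constant $C=C(u)>0$ such that
$$C^{-1}|\xi|^{-n}\le u(\xi)\le C|\xi|^{-n}\quad\text{for all }\xi\ne0\text{ close to }0.$$
\end{theorem}

\begin{remark}
Theorem~\ref{Th3} is the CR version of Schoen's Harnack inequality (see Li and Zhang~\cite{LZ}), and concentrating bubbles show that it is sharp. Theorem~\ref{Th4} is the CR version of the bounds of Caffarelli, Gidas and Spruck~\cite{CGS}, and its second alternative occurs by the examples of Afeltra~\cite{Af}. We do not prove an analogue of the asymptotic symmetry in~\cite{CGS}, and we do not know whether Theorem~\ref{Th3} holds on all the manifolds of Theorem~\ref{Th1}.
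\end{remark}

Theorems~\ref{Th1} and~\ref{Th2} are proved in Section~\ref{Sec2}. As in~\cite{CLMR,CMRW,FV}, we multiply the Jerison--Lee identity by the square of a cutoff function $\varphi$, which leaves a remainder $\int\omega|\partial\varphi|^2$. The weight $\omega$ is large on concentrated bubbles, where $A$ is small, and this is the reason for the growth conditions in those papers. The new step is to adapt $\varphi$ to the solution. At the points where $u$ does not resemble a bubble, $\omega$ is controlled by $A$ (Lemma~\ref{Lem5}). The other points form small isolated clusters at each scale (Lemma~\ref{Lem7}), so that $\varphi$ can be made constant on them (Lemma~\ref{Lem8}). A lower bound for $A$ at the natural scale of the solution also plays a role in~\cite{Li}, where it is obtained by compactness in $\H^n$.

Theorems~\ref{Th3} and~\ref{Th4} are proved in Section~\ref{Sec3} by combining Theorem~\ref{Th1} with the Pohozaev identity. That argument belongs to the blow-up analysis of Schoen and Y.~Y.~Li~\cite{YYLi}, developed in $\H^n$ by Qiang, Tang and Wang~\cite{QTW}. Zhang~\cite{Zh} derived a Schoen-type inequality from a classification theorem for the $p$-Laplacian, and we use the Pohozaev invariant of a singularity as Korevaar, Mazzeo, Pacard and Schoen~\cite{KMPS} do.

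\section{Proofs of Theorems~\ref{Th1} and~\ref{Th2}}\label{Sec2}

In this section, $M$ is as in Theorem~\ref{Th1}. Thus $M$ is a strictly pseudoconvex pseudohermitian manifold with zero torsion, and the flow $\phi_t$ of the Reeb field $T$ preserves $\theta$ and $J$. We use local frames $Z_\alpha$ of $T^{1,0}M$ whose dual coframes satisfy $d\theta=2\I\,\theta^\alpha\wedge\theta^{\ov\alpha}$. In $\H^n$, we have $T=\partial_t$ and $Z_\alpha=\partial_{z_\alpha}+\I\ov{z_\alpha}\partial_t$. Subscripts denote Tanaka--Webster derivatives, the index $0$ refers to $T$, and repeated indices are summed. Derivation along $T$ commutes with the other derivatives, and (see Lee~\cite{Lee})
\begin{equation}\label{Comm}
\begin{gathered}
f_{\alpha\beta}=f_{\beta\alpha},\qquad f_{\alpha\ov\beta}-f_{\ov\beta\alpha}=2\I\delta_{\alpha\ov\beta}f_0,\qquad f_{\alpha\ov\beta\ov\gamma}=f_{\alpha\ov\gamma\ov\beta},\\
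f_{\alpha\beta\ov\alpha}=f_{\alpha\ov\alpha\beta}+2\I f_{0\beta}+\Ric_{\beta\ov\gamma}f_\gamma.
\end{gathered}
\end{equation}
Let $\mathfrak g$ be the horizontal metric for which the real and imaginary parts of the $2Z_\alpha$ are orthonormal. Completeness and the volume $|\cdot|$ refer to $\mathfrak g+\theta\otimes\theta$. The distance $d$, balls and Lipschitz constants refer to the Carnot--Carath\'eodory distance of $\mathfrak g$. For real $\psi$, we put $|\partial\psi|^2:=\psi_\alpha\psi_{\ov\alpha}$, so that $|\partial\psi|\le\Lip\psi$ almost everywhere. We set $Q:=2n+2$ and $\kappa:=Q/(Q-2)$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$.

Baudoin, Bonnefont and Garofalo~\cite{BBG} proved that for all $x\in M$, $r>0$ and Lipschitz functions $\psi$,
\begin{equation}\label{DP}
|B_{2r}(x)|\le C|B_r(x)|\quad\text{and}\quad\int_{B_r(x)}|\psi-\ov\psi|^2\le Cr^2\int_{B_r(x)}|\partial\psi|^2,
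\end{equation}
where $\ov\psi$ is the mean of $\psi$ on $B_r(x)$. We need the doubling property with its exact exponent. We obtain it by Riemannian approximation, a device also used in~\cite{BBGM}.

\begin{lemma}\label{Lem1}
For all $x\in M$ and $0<r\le R$, we have $|B_R(x)|\le C(R/r)^Q|B_r(x)|$ and $|B_R(x)|\le CR^Q$.
\end{lemma}

\begin{proof}
For real $\psi,\chi\in C_c^\infty(M)$, \eqref{Comm} gives $n\int\psi\chi_0=-\Imag\int\psi_{\ov\alpha}\chi_\alpha$. Taking $\chi=\psi\circ\phi_t$ and integrating in $t$, we get
$$\int\psi\,(\psi\circ\phi_t)\ge\int\psi^2-|t|\int|\partial\psi|^2.$$
By density, this holds for $\psi=\min\{1,(2-d(x,\cdot)/r)_+\}$, and the right-hand side is then positive for $|t|\le cr^2$ by \eqref{DP}. Hence $B_{2r}(x)$ meets its image under $\phi_t$, and
\begin{equation}\label{Reeb}
d(x,\phi_t(x))<4r\quad\text{for }|t|\le cr^2.
\end{equation}

The metric $\mathfrak g+R^{-2}\theta\otimes\theta$ is complete, and its volume is $R^{-1}|\cdot|$. By O'Neill's formulas~\cite[Chapter~9]{Be}, its Ricci tensor is nonnegative on $T$, has no mixed part, and equals $\Ric-CR^{-2}\mathfrak g$ on horizontal vectors. If $\widetilde B_r$ denotes its balls centered at $x$, the Bishop--Gromov theorem therefore gives
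$$|\widetilde B_R|\le C(R/r)^{2n+1}|\widetilde B_r|\quad\text{and}\quad|\widetilde B_R|\le CR^{2n+2}.$$
Clearly $B_R(x)\subset\widetilde B_R$. If a curve $\gamma$ issued from $x$ has length less than $r$ for this metric, then $t(s):=\int_0^s\theta(\dot\gamma)$ satisfies $|t(s)|<rR$, and $\phi_{-t(s)}(\gamma(s))$ is a horizontal curve of length less than $r$. Thus $\widetilde B_r\subset\bigcup_{|t|<rR}\phi_t(B_r(x))$. By \eqref{Reeb}, this set is covered by at most $CR/r$ sets of the form $\phi_t(B_{5r}(x))$. Hence $|\widetilde B_r|\le C(R/r)|B_r(x)|$, and the lemma follows.
\end{proof}

We recall two standard consequences of \eqref{DP} and Lemma~\ref{Lem1} (see Saloff-Coste~\cite{SC} and~\cite[Chapters~4 and~8]{BB}). Let $B=B_r(x)$. If $\psi$ is Lipschitz and vanishes outside $B$, then
\begin{equation}\label{Sob}
\left(\frac1{|B|}\int_B|\psi|^{2\kappa}\right)^{1/\kappa}\le\frac C{|B|}\int_B\left(r^2|\partial\psi|^2+\psi^2\right).
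\end{equation}
If $w>0$ and $\Delta_bw\ge0$ in $B_{2r}(x)$, and $0<q<\kappa$, then
\begin{equation}\label{WH}
\left(\frac1{|B|}\int_Bw^q\right)^{1/q}\le C(n,q)\inf_Bw.
\end{equation}
The next lemma is the endpoint form of \eqref{WH}.

\begin{lemma}\label{Lem2}
Let $w>0$ be smooth with $\Delta_bw\ge0$ in $B_{8r}(x)$, and $m:=\inf_{B_r(x)}w$. Then
\begin{equation}\label{Weak}
|\{w\ge\tau\}\cap B_r(x)|\le C(m/\tau)^\kappa|B_r(x)|\quad\forall\tau>0.
\end{equation}
In particular, $m\ge c(s/r)^{2n}\inf_{B_s(x)}w$ for all $s\le r$.
\end{lemma}

\begin{proof}
All balls are centered at $x$. Let $e:=1/(2n)$. Testing $\Delta_bw\ge0$ with $w^{-e}$ times the square of a cutoff function and using \eqref{WH}, we get
$$\int_{B_{2r}}w^{-1-e}|\partial w|^2\le Cr^{-2}\int_{B_{4r}}w^{1-e}\le Cr^{-2}m^{1-e}|B_r|.$$
Since $1+e<\kappa$, the Cauchy--Schwarz inequality and \eqref{WH} then give $\int_{B_{2r}}|\partial w|\le Cr^{-1}m|B_r|$. Let $w_\tau:=\min\{w,\tau\}$ and $\eta:=\min\{1,(2-d(x,\cdot)/r)_+\}$. Testing with $(\tau-w_\tau)\eta^2$ yields
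$$\int|\partial w_\tau|^2\eta^2\le2\tau\int|\partial w||\partial\eta|\le C\tau mr^{-2}|B_r|.$$
Moreover, $\int_{B_{2r}}w_\tau^2\le\tau\int_{B_{2r}}w\le C\tau m|B_r|$. Applying \eqref{Sob} to $\eta w_\tau$, we obtain \eqref{Weak}. The last assertion follows from \eqref{Weak} and Lemma~\ref{Lem1}, because $Q/\kappa=2n$.
\end{proof}

From now on, $\Omega\subset M$ is a bounded open set and $u$ is a positive solution of \eqref{Eq} in a neighborhood of $\ov\Omega$. With the notation of~\cite{JL,FV}, we set
\begin{gather*}
f:=\tfrac1n\ln u-\ln2,\qquad a:=|\partial f|^2+e^{2f},\qquad g:=a-\I f_0,\\
D_{\alpha\beta}:=f_{\alpha\beta}-2f_\alpha f_\beta,\qquad E_{\alpha\ov\beta}:=f_{\alpha\ov\beta}+g\delta_{\alpha\ov\beta},\\
D_\alpha:=D_{\alpha\beta}f_{\ov\beta},\qquad E_\alpha:=E_{\alpha\ov\beta}f_\beta,\qquad G_\alpha:=\I f_{0\alpha}+gf_\alpha.
\end{gather*}
Then \eqref{Eq} reads $f_{\alpha\ov\alpha}=-ng$, and $E_{\alpha\ov\beta}$ is Hermitian and trace-free. We define
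\begin{multline}\label{DefA}
A:=e^{2(n-1)f}\Big(e^{2f}\big(|D_{\alpha\beta}|^2+|E_{\alpha\ov\beta}|^2\big)+|D_{\alpha\beta}f_{\ov\gamma}+E_{\alpha\ov\gamma}f_\beta|^2\\
+|G_\alpha|^2+|G_\alpha+D_\alpha|^2+|G_\alpha-E_\alpha|^2+a\Ric_{\alpha\ov\beta}f_{\ov\alpha}f_\beta\Big).
\end{multline}
The Jerison--Lee identity (\cite[Proposition~4.1]{JL}; see~\cite{W,CMRW} for Sasakian manifolds) states that
\begin{equation}\label{JLI}
\Real\Big(e^{2(n-1)f}\big(g(D_\alpha+E_\alpha)-\I f_0(D_\alpha-3E_\alpha+3G_\alpha)\big)\Big)_{\ov\alpha}=A.
\end{equation}
It can be checked by expanding the left-hand side with the following consequences of \eqref{Comm}:
\begin{equation}\label{Dg}
g_\alpha=D_\alpha+E_\alpha-G_\alpha+2gf_\alpha,\qquad\ov g_\alpha=D_\alpha+E_\alpha+G_\alpha,
\end{equation}
\begin{align*}
D_{\alpha,\ov\alpha}&=|D_{\alpha\beta}|^2+\Ric_{\alpha\ov\beta}f_{\ov\alpha}f_\beta+f_{\ov\alpha}\big((2-n)D_\alpha+(n+2)(G_\alpha-E_\alpha)\big),\\
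E_{\alpha,\ov\alpha}&=|E_{\alpha\ov\beta}|^2+(1-n)f_\alpha g_{\ov\alpha},\\
\Imag G_{\alpha,\ov\alpha}&=-\Imag\big(f_{\ov\alpha}(D_\alpha+(2n+1)G_\alpha)\big).
\end{align*}
We also set
$$P:=e^{-f}|g|,\qquad\rho:=|g|^{-1/2},\qquad\omega:=e^{2(n-1)f}|g|^2,\qquad\cN:=A/\omega.$$
The function $P$, whose square is the function $\Psi$ of~\cite{CLMR}, is constant for a bubble, and $\rho$ is the natural length scale of $u$. Note that
\begin{equation}\label{Rel}
u=2^n(P\rho^2)^{-n},\qquad\omega=4^{-n}u^2P^2\le\rho^{-Q},\qquad|\partial\ln u|\le n\rho^{-1}.
\end{equation}
The next lemma collects what we need from the equation. The proof of its last inequality adapts that of~\cite[Lemma~2.3]{FV}.

\begin{lemma}\label{Lem3}
We have $|\partial\ln P|^2\le C\cN$. Moreover, for every Lipschitz function $\psi$ with compact support in $\Omega$,
\begin{align}
\int A\psi^2&\le C\int\omega|\partial\psi|^2,\label{Cac}\\
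\int|g|\psi^2&\le C\int\left(|\partial\psi|^2+\cN\psi^2\right).\label{Hardy}
\end{align}
\end{lemma}

\begin{proof}
Since $\Ric\ge0$, \eqref{DefA} gives $|D_\alpha|+|E_\alpha|+|G_\alpha|\le C|g|\sqrt{\cN}$. The first assertion follows because, by \eqref{Dg},
$$(\ln P)_\alpha=\frac{D_\alpha+E_\alpha-G_\alpha}{2g}+\frac{D_\alpha+E_\alpha+G_\alpha}{2\ov g}.$$
The vector field in \eqref{JLI} has norm at most $C\sqrt{\omega A}$. Multiplying \eqref{JLI} by $\psi^2$, integrating by parts and using the Cauchy--Schwarz inequality, we obtain \eqref{Cac}.

Testing $\Delta_bf=na$ with $\psi^2$ gives $\int a\psi^2\le4\int|\partial\psi|^2$. Let $\sigma:=f_0/|g|$. Since $|f_{0\alpha}|\le|G_\alpha|+|g||\partial f|$ and $\ln|g|=\ln P+f$, we have $|\partial\sigma|\le2|\partial f|+C\sqrt{\cN}$. As $nf_0=\Imag f_{\alpha\ov\alpha}$, it follows that
$$n\int f_0\sigma\psi^2=-\Imag\int f_\alpha(\sigma\psi^2)_{\ov\alpha}\le C\int\left(a\psi^2+\cN\psi^2+|\partial\psi|^2\right).$$
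Since $|g|\le a+f_0\sigma$, these two estimates give \eqref{Hardy}.
\end{proof}

For $x\in\Omega$, we consider the functions
$$\ell_x:=\left|\log_2\frac P{P(x)}\right|\quad\text{and}\quad\ell_x':=\max\left\{\ell_x,\left|\log_2\frac u{u(x)}\right|\right\},$$
and the subsets $\cY(x):=\{\ell_x<3\}$ and $\cZ(x):=\{\ell_x'<2\}$ of $\Omega$. We first treat the case where $\cZ(x)$ has small density, by De Giorgi's iteration.

\begin{lemma}\label{Lem4}
There is $\vartheta=\vartheta(n)\in(0,1)$ such that if $B=B_s(x)\subset\Omega$, $s\le\rho(x)$ and $|\cZ(x)\cap B|<\vartheta|B|$, then
$$|\{\ell_x'\le1\}\cap B_{s/2}(x)|\le s^2\int_{\cZ(x)\cap B}\cN.$$
\end{lemma}

\begin{proof}
Let $\zeta:=\max\{\ell_x',2d(x,\cdot)/s\}$, so that $\{\zeta<2\}=\cZ(x)\cap B$. On this set, we have $\rho\ge\rho(x)/4\ge s/4$, and so $|\partial\zeta|^2\le C(s^{-2}+\cN)$ by \eqref{Rel} and Lemma~\ref{Lem3}. Set
$$y_j:=\frac{|\{\zeta<1+2^{-j}\}|}{|B|}\quad\text{and}\quad I:=\frac{s^2}{|B|}\int_{\{\zeta<2\}}\cN.$$
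Applying \eqref{Sob} to $(1+2^{-j}-\zeta)_+$, we get $y_{j+1}^{1/\kappa}\le C4^j(y_j+I)$. If $y_j>I$ for all $j$, then $y_{j+1}\le C4^{j\kappa}y_j^\kappa$, and so $y_j\to0$ provided that $y_0<\vartheta$ with $\vartheta$ small. This is impossible, since $\{\zeta<1\}$ is a neighborhood of $x$. Hence $y_j\le I$ for some $j$, which proves the lemma.
\end{proof}

Let $K\ge4$ and $\varepsilon>0$ be parameters. Given $x$ and $s>0$ with $B_{16Ks}(x)\subset\Omega$, we say that $x$ is \emph{$s$-flat} if both of the following hold:
\begin{gather}
|\cZ(x)\cap B_s(x)|\ge\vartheta|B_s(x)|,\label{F1}\\
s^2\int_{\cY(x)\cap B_{Ks}(x)}\cN\le\varepsilon|B_s(x)|.\label{F2}
\end{gather}
By Lemma~\ref{Lem2}, condition \eqref{F1} alone implies
\begin{equation}\label{Low}
\inf_{B_r(x)}u\ge c\,(s/r)^{2n}u(x)\quad\text{for }s\le r\le2Ks.
\end{equation}
At the points which are not flat, $\omega$ is controlled by $A$.

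\begin{lemma}\label{Lem5}
Let $s>0$ and $X$ be a measurable set such that every $x\in X$ satisfies $B_{16Ks}(x)\subset\Omega$ and $\rho(x)\ge s$, and is not $s$-flat. Then
$$\int_X\omega\le C(n,K,\varepsilon)\,s^2\int_\Omega A.$$
\end{lemma}

\begin{proof}
In this proof, constants may depend on $K$ and $\varepsilon$. For $j,k\in\mathbb Z$, let $X_{jk}$ be the part of $X$ where $2^j\le P<2^{j+1}$ and $2^k\le u<2^{k+1}$. Choose a maximal $s/2$-separated subset of $X_{jk}$, and call its elements centers. The balls of radius $s/2$ around the centers cover $X_{jk}$. For each center $x$, put $F_x:=\cZ(x)\cap B_s(x)$ if \eqref{F1} fails, and $F_x:=\cY(x)\cap B_{Ks}(x)$ otherwise. Then
$$|X_{jk}\cap B_{s/2}(x)|\le Cs^2\int_{F_x}\cN,$$
by Lemma~\ref{Lem4} in the first case, and because \eqref{F2} fails in the second. We have $\omega\le16\omega(x)$ on $X_{jk}$ by \eqref{Rel}. We also have $\omega\ge c\,\omega(x)$ on $F_x$, by \eqref{Rel} and, in the second case, \eqref{Low}. Therefore
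$$\int_{X_{jk}\cap B_{s/2}(x)}\omega\le Cs^2\int_{F_x}A.$$

It remains to see that the sets $F_x$ have bounded overlap. Let $y\in F_x$. Then $2^j$ is comparable to $P(y)$. In the first case, $2^k$ is comparable to $u(y)$. In the second, it is comparable to $\inf_{B_{Ks}(y)}u$, by \eqref{Low} and because $x\in B_{Ks}(y)\subset B_{2Ks}(x)$. So $y$ determines $(j,k)$ up to a bounded number of choices. For each choice, $B_{Ks}(y)$ contains a bounded number of centers, by \eqref{DP}.
\end{proof}

Around a flat point, $P$ is almost constant and $u$ decays at the rate of a bubble.

\begin{lemma}\label{Lem6}
For each $K\ge4$, there is $\varepsilon=\varepsilon(n,K)>0$ such that every $s$-flat point $x$ satisfies
\begin{equation}\label{Dens}
|B_r(y)\setminus\cY(x)|<\vartheta|B_r(y)|\quad\text{if }r\ge s\text{ and }B_r(y)\subset B_{Ks}(x)
\end{equation}
and
\begin{equation}\label{Up}
\inf_{B_r(x)}u\le C\left(P(x)r^2\right)^{-n}\quad\text{for }s\le r\le Ks/2,
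\end{equation}
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $B^*:=B_{Ks}(x)$ and $\chi:=\min\{1,(3-\ell_x)_+\}$. Then $\chi=1$ on $\cZ(x)$, $\chi=0$ outside $\cY(x)$, and $|\partial\chi|^2\le C\cN\mathbf 1_{\cY(x)}$. By \eqref{F1}, \eqref{DP} and \eqref{F2},
\begin{align*}
\vartheta|B_s(x)|\,|\{\chi\le\tfrac12\}\cap B^*|&\le4\int_{B^*}\int_{B^*}(\chi(y)-\chi(y'))^2\,dy\,dy'\\
&\le CK^2\varepsilon|B_s(x)||B^*|.
\end{align*}
By Lemma~\ref{Lem1}, we can thus choose $\varepsilon\le K^{-2}$ so small that
\begin{equation}\label{Exc}
|\{\chi\le\tfrac12\}\cap B^*|\le\tfrac\vartheta2|B_s(y)|\quad\forall y\in B^*.
\end{equation}
This gives \eqref{Dens}. Next, we apply \eqref{Hardy} to $\psi=\chi\min\{1,(2-d(x,\cdot)/r)_+\}$. Since $\varepsilon s^{-2}\le r^{-2}$, the right-hand side is at most $Cr^{-2}|B_r(x)|$ by \eqref{F2}. By \eqref{Exc} and the identity $2|g|=Pu^{1/n}$, the left-hand side is at least $cP(x)(\inf_{B_r(x)}u)^{1/n}|B_r(x)|$. This gives \eqref{Up}.
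\end{proof}

Let $\Lambda\ge4$ be a power of $2$, to be fixed below. We take $K:=4\Lambda^2$, and $\varepsilon$ as in Lemma~\ref{Lem6}. Let $s_0>0$ and an open set $\Omega'$ be such that $B_{16Ks_0}(x)\subset\Omega$ for all $x\in\Omega'$. When $\rho(x)<s_0$, we denote by $r(x)$ the number of the form $2^{-j}s_0$ such that $r(x)\le\rho(x)<2r(x)$. For $k\ge0$, we set $s_k:=\Lambda^{-k}s_0$ and
$$S_k:=\{x\in\Omega':\ s_{k+1}\le\rho(x)<s_k\text{ and }x\text{ is }r(x)\text{-flat}\}.$$
These sets are measurable, and only finitely many are nonempty since $\inf_\Omega\rho>0$. For $x\in S_k$, we have $s_{k+1}\le r(x)<s_k$, so \eqref{Rel}, \eqref{Low} and \eqref{Up} give
\begin{equation}\label{Two}
c\left(P(x)r^2\right)^{-n}\le\inf_{B_r(x)}u\le C\left(P(x)r^2\right)^{-n}\quad\text{for }s_k\le r\le2\Lambda s_k,
\end{equation}
with $c$ and $C$ independent of $\Lambda$. A \emph{cluster} of $S_k$ is an equivalence class of $S_k$, two points being equivalent if they are joined by a finite chain in $S_k$ with steps of length at most $6s_k$.

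\begin{lemma}\label{Lem7}
There is an integer $N=N(n)\ge1$ such that the following hold for all $k\ge0$ if $\Lambda$ is large enough in terms of $n$.
\begin{enumerate}
\item[(i)] Every cluster of $S_k$ has diameter at most $8Ns_k$.
\item[(ii)] If $x\in\Omega'$, $d(x,S_k)\le3s_k$ and $\rho(x)\ge\Lambda s_k$, then $x$ is not $s_k$-flat.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x_1,\dotsc,x_m\in S_k$ have mutual distances between $2s_k$ and $\Lambda s_k$, and be ordered so that $P(x_1)=\max_jP(x_j)$. The balls $B_{s_k}(x_j)$ are disjoint and contained in $B^*:=B_{2\Lambda s_k}(x_1)$. By Lemma~\ref{Lem1}, each has volume at least $c\Lambda^{-Q}|B^*|$. By \eqref{Two}, we have $u\ge\tau:=c(P(x_1)s_k^2)^{-n}$ on each of them, while $\inf_{B^*}u\le C\Lambda^{-2n}\tau$. Hence \eqref{Weak} gives
$$m\Lambda^{-Q}\le C\Lambda^{-2n\kappa}=C\Lambda^{-Q}.$$
Thus $m\le N$ for some $N$ depending only on $n$.

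Take $\Lambda\ge16N+12$, and suppose that a chain reaches distance $8Ns_k$ from its initial point. For $0\le j\le N$, select the first point of the chain at distance at least $8js_k$ from the initial point. Its distance is less than $(8j+6)s_k$. We obtain $N+1$ points with mutual distances between $2s_k$ and $\Lambda s_k$, a contradiction.

(ii) Suppose that $x$ is $s_k$-flat, and choose $y\in S_k$ with $d(x,y)<4s_k$. Then $B_{s_k}(x)\subset B_{Kr(y)}(y)$. By \eqref{F1} at $x$ and \eqref{Dens} at $y$, the sets $\cZ(x)$ and $\cY(y)$ intersect, so $P(x)\ge P(y)/32$. By \eqref{Two},
$$u(x)\ge\inf_{B_{5s_k}(y)}u\ge c\left(P(y)s_k^2\right)^{-n}.$$
Therefore $2\rho(x)^{-2}=P(x)u(x)^{1/n}\ge cs_k^{-2}$, which contradicts $\rho(x)\ge\Lambda s_k$ if $\Lambda$ is large.
\end{proof}

We now put $L:=8N+4$ and fix $\Lambda\ge L^2$ for which Lemma~\ref{Lem7} holds. Then $\Lambda$, $K$ and $\varepsilon$ depend only on $n$. For $x\in M$, let $k(x)$ be the largest $k$ such that $d(x,S_k)\le3s_k$, with $k(x):=0$ if there is none. The next lemma provides our cutoff functions.

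\begin{lemma}\label{Lem8}
For every Lipschitz function $\eta:M\to[0,1]$, there is a Lipschitz function $\varphi:M\to[0,1]$ such that:
\begin{enumerate}
\item[(i)] $\varphi(x)=\eta(x)$ whenever $\eta$ is constant on $B_{2Ls_0}(x)$;
\item[(ii)] $\varphi$ is constant near each point of $\bigcup_kS_k$;
\item[(iii)] $|\partial\varphi(x)|\le L^{k(x)+1}\Lip\eta$ for almost every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $S_k$ has finitely many clusters, since they are $6s_k$-separated. For each cluster $\mathcal C$ of $S_k$, choose $x_{\mathcal C}\in\mathcal C$ and let $\zeta_{\mathcal C}:=\min\{1,(3-d(\cdot,\mathcal C)/s_k)_+\}$. For fixed $k$, the sets $\{\zeta_{\mathcal C}>0\}$ are disjoint, and by Lemma~\ref{Lem7}(i) each lies within distance $(L-1)s_k$ of $x_{\mathcal C}$. Starting from $\varphi_{-1}:=\eta$, we define
$$\varphi_k:=\varphi_{k-1}+\sum_{\mathcal C\text{ cluster of }S_k}\zeta_{\mathcal C}\big(\varphi_{k-1}(x_{\mathcal C})-\varphi_{k-1}\big).$$
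The sequence is eventually constant, and we call $\varphi$ its limit. We have $0\le\varphi_k\le1$. Since $\Lip\zeta_{\mathcal C}\le1/s_k$ and $d$ is a length metric, we also have $\Lip\varphi_k\le L\Lip\varphi_{k-1}$. As $\varphi=\varphi_{k(x)}$ near $x$, this proves (iii).

If $\varphi_{k-1}$ is constant on $B_r(x)$, then $\varphi_k=\varphi_{k-1}$ on $B_{r-Ls_k}(x)$. Since $\sum_{k\ge0}Ls_k<2Ls_0$, this proves (i). Finally, if $x\in S_k$, then $\varphi_k$ is constant on $B_{2s_k}(x)$. Since $\sum_{j>k}Ls_j\le s_k$, the same observation shows that $\varphi$ is constant on $B_{s_k}(x)$, which proves (ii).
\end{proof}

We are ready to prove the local estimate, and then the rigidity theorem.

\begin{proof}[Proof of Theorem~\ref{Th2}]
All balls are centered at $x_0$, and we write $F(r):=\int_{B_r}A$. Let $R\le R_1<R_2\le3R/2$ and $h:=R_2-R_1$. We take $\Omega:=B_{R_2}$, $\Omega':=B_{R_1+3h/4}$ and $s_0:=\sigma h$, where $0<\sigma\le1/(64K)$. Let $\eta:M\to[0,1]$ be equal to $1$ on $B_{R_1+h/4}$ and to $0$ outside $B_{R_1+h/2}$, with $\Lip\eta\le4/h$. The function $\varphi$ given by Lemma~\ref{Lem8} equals $1$ on $B_{R_1}$ and has compact support in $\Omega'$. Its gradient vanishes on $\bigcup_kS_k$. Let $x$ be any other point of $\Omega'$, and $k:=k(x)$. There are three cases.
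\begin{enumerate}
\item[(a)] If $k\ge1$ and $\rho(x)\ge\Lambda s_k$, we set $s(x):=s_k$. By Lemma~\ref{Lem7}(ii), $x$ is not $s(x)$-flat.
\item[(b)] If (a) does not hold and $\rho(x)<s_0$, we set $s(x):=r(x)$. Then $x$ is not $s(x)$-flat, since it belongs to no $S_j$.
\item[(c)] Otherwise, $k=0$ and $\rho(x)\ge s_0$.
\end{enumerate}
In cases (a) and (b), $s(x)$ is of the form $2^{-j}s_0$ and $s(x)\le\min\{\rho(x),\Lambda s_k\}$. Since $L^2\le\Lambda$, Lemma~\ref{Lem8}(iii) gives
$$|\partial\varphi(x)|^2\le16\Lambda^{k+1}h^{-2}\le Ch^{-2}s_0/s(x).$$
In case (c), we have $\omega|\partial\varphi|^2\le Cs_0^{-Q}h^{-2}$ by \eqref{Rel}. Applying Lemma~\ref{Lem5} to each of the sets $\{s(x)=2^{-j}s_0\}$ and using \eqref{Cac} and Lemma~\ref{Lem1}, we obtain
\begin{align*}
F(R_1)\le C\int\omega|\partial\varphi|^2&\le Ch^{-2}\Big(\sum_{j\ge0}2^j(2^{-j}s_0)^2F(R_2)+s_0^{-Q}|B_{2R}|\Big)\\
&\le C\sigma^2F(R_2)+C\sigma^{-Q}h^{-Q-2}R^Q.
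\end{align*}
We fix $\sigma=\sigma(n)$ so that the coefficient of $F(R_2)$ is at most $2^{-Q-3}$, and iterate this inequality along the radii $(3-2^{-j})R/2$, $j\ge0$. Since $F(3R/2)<\infty$, we get
$$F(R)\le C\sum_{j\ge0}2^{-(Q+3)j}(2^{-j}R)^{-Q-2}R^Q\le CR^{-2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
Theorem~\ref{Th2} gives $A\equiv0$. Hence $D_{\alpha\beta}$, $E_{\alpha\ov\beta}$ and $G_\alpha$ vanish, and $P$ is constant by Lemma~\ref{Lem3}. The conclusion can now be reached as in~\cite{CMRW}; we include a short argument. By \eqref{Dg}, the function $w:=1/g$ satisfies
$$w_{\ov\alpha}=0,\qquad w_\alpha=-2wf_\alpha,\qquad w_{\alpha\beta}=0,\qquad w_{\alpha\ov\beta}=2\delta_{\alpha\ov\beta},$$
and so $w_0=-\I$ by \eqref{Comm}. Write $w=q+P^{-2}-\I t$, where $q$ and $t$ are real functions. Then $q=|\partial f|^2/|g|^2$, and
$$Tq=0,\quad Tt=1,\quad t_\alpha=\I q_\alpha,\quad q_{\alpha\beta}=0,\quad q_{\alpha\ov\beta}=\delta_{\alpha\ov\beta},\quad|\partial q|^2=q.$$
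Since $Tt=1$, the Reeb flow identifies $M$ with $M_0\times\R$, where $M_0$ is the space of orbits and $t$ is the second coordinate. The pair $(\mathfrak g,J)$ descends to a complete K\"ahler structure on $M_0$, and $q$ descends to a function with $\nabla^2q=2\mathfrak g$. By Tashiro's theorem~\cite{Ta}, a complete Riemannian manifold carrying such a function is Euclidean. As $J$ is parallel and $|\partial q|^2=q$, we may identify $M_0$ with $\C^n$ in such a way that $q=|z|^2$.

In the coordinates $(z,t)$, we have $T=\partial_t$. Since $t_\alpha=\I q_\alpha$, the horizontal lift of $\partial_{z_\alpha}$ is $\partial_{z_\alpha}+\I\ov{z_\alpha}\partial_t$. This is the standard structure of $\H^n$. Finally,
$$u=2^n(P|w|)^{-n}=2^nP^{-n}\left|t+\I|z|^2+\I P^{-2}\right|^{-n},$$
which is \eqref{Bubble} with $\mu=0$ and $\lambda=\I P^{-2}$.
\end{proof}

\section{Proofs of Theorems~\ref{Th3} and~\ref{Th4}}\label{Sec3}

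In this section, $M=\H^n$, and we write \eqref{Eq} as $\Delta_bu=c_0u^p$, where $c_0:=n^2/4$ and $p:=1+2/n$. We use the Kor\'anyi distance $|y^{-1}\xi|$ and its balls $\cB_r(y)$. With $\delta_r(z,t):=(rz,r^2t)$, the equation is invariant under left translations and under $u\mapsto r^nu\circ\delta_r$. The automorphisms of $(\H^n,\theta,J)$ are generated by left translations and unitary rotations, so by Theorem~\ref{Th1} all entire solutions are of the form \eqref{Bubble}. We denote by $\Gamma(\xi)=\Gamma_1|\xi|^{-2n}$ the fundamental solution of $\Delta_b$, where $\Gamma_1>0$ is a constant, and we put $\Gamma^y(\xi):=\Gamma(y^{-1}\xi)$.

Besides the minimum principle and the interior and Harnack estimates for $\Delta_b$ with a bounded potential, we use the following facts (see~\cite{BLU,FS}). A positive superharmonic function on a punctured ball extends superharmonically to the ball, and \eqref{WH} holds for the extension. Every nonnegative superharmonic function $h$ on $\H^n$ equals $a+\int\Gamma^y\,d\nu(y)$, where $a\ge0$ is a constant and $\nu=\Delta_bh$.

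We write the Pohozaev identity of Garofalo and Lanconelli~\cite{GL} in weak form. Let $X$ be the generator of the dilations. For $\eta\in C_c^\infty(\H^n)$, we set
\begin{align*}
I_\eta(w)&:=\int\Big((Xw+nw)\Real(w_\alpha\eta_{\ov\alpha})-\tfrac12|\partial w|^2X\eta\Big),\\
\Pi_\eta(w)&:=I_\eta(w)+\frac{c_0}{p+1}\int w^{p+1}X\eta.
\end{align*}
These quantities only involve $w$ on the support of $d\eta$. Since $[Z_\alpha,X]=Z_\alpha$ and $\operatorname{div}X=Q$, an integration by parts gives
\begin{equation}\label{Poh}
I_\eta(w)=\int\eta\,(Xw+nw)\Delta_bw
\end{equation}
for smooth $w$. As $Q=n(p+1)$, it follows that $\Pi_\eta(u)=0$ if $u$ solves \eqref{Eq} near the support of $\eta$. Hence, for a solution $u$ in a punctured ball centered at $0$, the number $\Pi(u):=\Pi_\eta(u)$ is the same for all $\eta$ supported in the ball and equal to $1$ near $0$. It is invariant under $u\mapsto r^nu\circ\delta_r$.

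If $\eta=1$ near $0$ and $h_1$ is harmonic near the support of $\eta$, then
\begin{equation}\label{Mass}
I_\eta(b\Gamma+h_1)=nb\,h_1(0)\quad\forall b\in\R.
\end{equation}
Indeed, let $\widetilde\Gamma$ be smooth and equal to $\Gamma$ outside $\cB_1$. For small $r$, replacing $\Gamma$ by $r^{-2n}\widetilde\Gamma\circ\delta_{1/r}$ does not change the left-hand side. By \eqref{Poh}, this side therefore equals $C'b^2r^{-2n}+nb\,h_1(0)+o(1)$ as $r\to0$, for some $C'\in\R$. This forces $C'b^2=0$ and gives \eqref{Mass}.

Both theorems rest on the following compactness lemma.

\begin{lemma}\label{Lem9}
Let $\Sigma$ be $\emptyset$ or $\{0\}$, $R_k\to\infty$, and $u_k$ be positive solutions of \eqref{Eq} in $\cB_{R_k}\setminus\Sigma$. Assume that $m_k:=\inf_{\cB_1\setminus\Sigma}u_k\to0$ and that $(m_ku_k)$ is locally bounded in $\H^n\setminus\Sigma$. Then, along a subsequence, $h_k:=u_k/m_k$ converges to a function $h=a+b\Gamma^y$, where $a,b\ge0$ and $y\in\H^n$, with $y=0$ if $b=0$. The convergence holds in distributions in $\H^n$ and smoothly away from $\Sigma\cup\{y\}$, and $\inf_{\cB_r}h_k\to\inf_{\cB_r}h$ for all $r>0$. Moreover:
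\begin{enumerate}
\item[(i)] if $\Sigma=\emptyset$, then $ab=0$;
\item[(ii)] if $\Sigma=\{0\}$, then $\Pi(u_k)\to0$, and $ab=0$ provided that $\Pi(u_k)=0$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $h_k$ are superharmonic in $\cB_{R_k}$. By \eqref{WH}, they are bounded in $L^1_{\mathrm{loc}}$ and locally bounded from below by positive constants. Along a subsequence, they converge in distributions to a positive superharmonic function $h$, and the measures $\nu_k:=\Delta_bh_k$ converge weakly to $\nu:=\Delta_bh$.

There is $\varepsilon_0=\varepsilon_0(n)>0$ such that $(u_k)$ is locally bounded in any ball $\cB\Subset\H^n\setminus\Sigma$ on which $\int_{\cB}u_k^{p+1}\le\varepsilon_0$ for large $k$. Otherwise, rescaling at a maximum point of $\operatorname{dist}(\cdot,\partial\cB)^nu_k$ would give a solution $U$ in $\cB_1$ with $U(0)=1$, $U\le2^n$ and $\int_{\cB_1}U^{p+1}\le\varepsilon_0$. The Harnack inequality excludes this for small $\varepsilon_0$.

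Outside $\Sigma$, we have $c_0u_k^{p+1}\,d\xi=(m_ku_k)\,d\nu_k$, and $m_ku_k$ is locally bounded. Hence $(u_k)$ is locally bounded in $\H^n\setminus(\Sigma\cup\Xi)$, where $\Xi$ is a set of atoms of $\nu$ that is locally finite in $\H^n\setminus\Sigma$. Away from $\Sigma\cup\Xi$, the Harnack inequality then shows that $(h_k)$ is locally bounded. Since $\Delta_bh_k=c_0m_k^{p-1}h_k^p$, the convergence is smooth there and $h$ is harmonic.

Suppose that $y\in\Xi$, and write $h=b\Gamma^y+h_1$ with $b:=\nu(\{y\})>0$. Then $h_1$ is nonnegative, superharmonic in $\H^n$ and harmonic near $y$. After translating $y$ to the origin, \eqref{Mass} gives, for $\eta$ with small support and equal to $1$ near the origin,
$$0=m_k^{-2}\Pi_\eta(u_k)=I_\eta(h_k)+O(m_k^{p-1})\longrightarrow nb\,h_1(y).$$
So $h_1\equiv0$, by the minimum principle. Thus either $\Xi=\{y\}$ and $h=b\Gamma^y$, or $\Xi=\emptyset$ and $h=a+b\Gamma$, with $b=0$ when $\Sigma=\emptyset$. This proves (i). When $\Sigma=\{0\}$, \eqref{Mass} shows in the same way that $m_k^{-2}\Pi(u_k)$ tends to $0$ in the first case and to $nab$ in the second. This proves (ii).

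Finally, pointwise convergence gives $\limsup_k\inf_{\cB_r}h_k\le\inf_{\cB_r}h$. The reverse inequality follows from $\inf_{\cB_r}h_k\ge\min_{\partial\cB_{r'}}h_k$, where $r'>r$ tends to $r$ and $y\notin\partial\cB_{r'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th3}]
By scaling, we may take $R=1$. Suppose that there are solutions $u_k$ in $\cB_3$ with $\sup_{\cB_1}u_k\cdot\inf_{\cB_2}u_k\to\infty$. Let $\xi_k$ maximize $(2-|\xi|)^{2n}u_k(\xi)$ in $\cB_2$, and set
$$\lambda_k:=u_k(\xi_k)^{-1/n},\qquad R_k:=\frac{2-|\xi_k|}{2\lambda_k},\qquad U_k(\xi):=\lambda_k^nu_k(\xi_k\,\delta_{\lambda_k}\xi).$$
Then $U_k(0)=1$, $U_k\le4^n$ in $\cB_{R_k}$, and $R_k^{2n}\inf_{\cB_{R_k}}U_k\to\infty$. In particular $R_k\to\infty$, and a subsequence of $(U_k)$ converges locally smoothly to a bubble $U$. Let $\beta:=c_0\int U^p$, and choose $\beta'>\beta$ such that $2U\le\beta'\Gamma$. The continuous function
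$$\mu_k(r):=\Gamma_1^{-1}r^{2n}\inf_{\cB_r}U_k$$
vanishes as $r\to0$, and $\mu_k(R_k)\to\infty$. Let $\sigma_k$ be the smallest $r$ with $\mu_k(r)=\beta'$. Then $\sigma_k\to\infty$. Moreover $\sigma_k/R_k\to0$, because $\mu_k(\sigma_k)\ge(\sigma_k/R_k)^{2n}\mu_k(R_k)$.

Let $r_k\le\sigma_k$ be any sequence tending to infinity. Lemma~\ref{Lem9} applies to $r_k^nU_k\circ\delta_{r_k}$ with $\Sigma=\emptyset$, since $m_k=\Gamma_1r_k^{-n}\mu_k(r_k)\le\Gamma_1\beta'r_k^{-n}$. For every $s>0$, we have
\begin{equation}\label{Nu}
\int_{\cB_s}\Delta_bh_k=\frac{c_0}{\Gamma_1\mu_k(r_k)}\int_{\cB_{sr_k}}U_k^p\ge\frac{\beta+o(1)}{\Gamma_1\beta'}.
\end{equation}
Thus $\Delta_bh$ has an atom at $0$. Since $ab=0$ and $\inf_{\cB_1}h=1$, we get $h=\Gamma/\Gamma_1$. In particular, $U_k/(\mu_k(r_k)\Gamma)\to1$ uniformly on $\partial\cB_{r_k}$.

This holds along every subsequence and for every choice of $r_k$. Hence there is $r_0$ such that $U_k\le2\beta'\Gamma$ in $\cB_{\sigma_k}\setminus\cB_{r_0}$ for large $k$. As $\Gamma^p$ is integrable at infinity, it follows that $c_0\int_{\cB_{\sigma_k}}U_k^p\to\beta$. We now pass to the limit in the equality in \eqref{Nu}, with $r_k=\sigma_k$ and $s=1$. The left-hand side tends to $1/\Gamma_1$ and the right-hand side to $\beta/(\Gamma_1\beta')$, which contradicts $\beta'>\beta$.
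\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th4}]
Let $\psi(r):=r^n\inf_{\cB_r\setminus\{0\}}u$. Applying Theorem~\ref{Th3} in $\cB_{|\xi|}(\xi)$, we obtain
\begin{equation}\label{Sand}
2^{-n}\psi(2|\xi|)\le|\xi|^nu(\xi)\le\frac C{\psi(2|\xi|)}\quad\text{for }0<|\xi|<1/2.
\end{equation}
If $\liminf_{r\to0}\psi(r)>0$, this is the second alternative. We assume from now on that $\liminf_{r\to0}\psi(r)=0$, and we show that the singularity is removable.

By \eqref{WH}, for $s$ in a compact subset of $(0,\infty)$, the ratio $\psi(sr)/\psi(r)$ stays between positive constants as $r\to0$. Let $r_k\to0$ be any sequence with $\psi(r_k)\to0$. By \eqref{Sand}, Lemma~\ref{Lem9} applies to $u_k:=r_k^nu\circ\delta_{r_k}$, with $\Sigma=\{0\}$ and $m_k=\psi(r_k)$. Since $\Pi(u_k)=\Pi(u)$, part (ii) gives first $\Pi(u)=0$ and then $ab=0$. Along a subsequence, we therefore have
$$\frac{\psi(sr_k)}{\psi(r_k)}\longrightarrow\psi_h(s):=s^n\inf_{\cB_s}h\quad\forall s>0,$$
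where either $h\equiv1$ and $\psi_h(s)=s^n$, or $h=b\Gamma^y$ and
\begin{equation}\label{Psih}
\psi_h(s)\le Cs^n\left(\frac{1+|y|}{s+|y|}\right)^{2n}.
\end{equation}
Here we used that $\sup_{\xi\in\cB_s}|y^{-1}\xi|$ is comparable to $s+|y|$. Distinguishing the cases $|y|\le1$ and $|y|\ge1$, we find $\tau=\tau(n)>1$ such that $\min\{\psi_h(\tau),\psi_h(1/\tau)\}\le1/4$ for all these limits.

Let $\psi_j:=\psi(\tau^{-j})$, so that $\liminf_j\psi_j=0$. By the preceding paragraph, there are $j_0\ge1$ and $\varepsilon_1\in(0,\psi_{j_0})$ such that
$$\min\{\psi_{j-1},\psi_{j+1}\}\le\psi_j/2\quad\text{whenever }j>j_0\text{ and }\psi_j<\varepsilon_1.$$
Let $j_1$ be the first index greater than $j_0$ with $\psi_{j_1}<\varepsilon_1$. Since $\psi_{j_1-1}>\psi_{j_1}$, induction gives $\psi_{j+1}\le\psi_j/2$ for all $j\ge j_1$. Hence $\psi(r)\le C'r^e$ for small $r$, with some $C'>0$ and $e\in(0,n)$. Moreover, every limit $h$ as above satisfies $\inf_{s\ge1}\psi_h(s)>0$, which rules out \eqref{Psih}. So $h\equiv1$ for every sequence $r_k\to0$, and
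$$u(\xi)\le2|\xi|^{-n}\psi(|\xi|)\le2C'|\xi|^{e-n}\quad\text{for small }\xi\ne0.$$

In particular, the measure $\Delta_bu$ has no atom at $0$. In $\cB_{1/2}$, the function $u$ is thus the sum of a harmonic function and of $c_0\int_{\cB_{1/2}}\Gamma^yu(y)^p\,dy$. By this formula, a bound $u=O(|\xi|^{-\lambda})$ with $0<\lambda<n$ implies that $u$ is bounded if $p\lambda<2$, and that $u=O(|\xi|^{-\lambda'})$ for every $\lambda'>p\lambda-2$ otherwise. Since $n-(p\lambda-2)=p(n-\lambda)$, we find after finitely many steps that $u$ is bounded near $0$. By the minimum principle, it is also bounded from below there by a positive constant. The interior estimates then show that $u$ is smooth in $\cB_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Af} C. Afeltra, \emph{Singular periodic solutions to a critical equation in the Heisenberg group}, Pacific J. Math. \textbf{305} (2020), 385--406.

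\bibitem{BBG} F. Baudoin, M. Bonnefont and N. Garofalo, \emph{A sub-Riemannian curvature-dimension inequality, volume doubling property and the Poincar\'e inequality}, Math. Ann. \textbf{358} (2014), 833--860.

\bibitem{BBGM} F. Baudoin, M. Bonnefont, N. Garofalo and I. H. Munive, \emph{Volume and distance comparison theorems for sub-Riemannian manifolds}, J. Funct. Anal. \textbf{267} (2014), 2005--2027.

\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, European Mathematical Society, 2011.

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

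\bibitem{CLMR} G. Catino, Y. Y. Li, D. D. Monticelli and A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, J. Eur. Math. Soc. (2025), DOI 10.4171/JEMS/1705.

\bibitem{CMRW} G. Catino, D. D. Monticelli, A. Roncoroni and X. Wang, \emph{Liouville theorems on pseudohermitian manifolds with nonnegative Tanaka--Webster curvature}, arXiv:2412.08500.

\bibitem{FV} J. Flynn and J. V\'etois, \emph{Liouville-type results for the CR Yamabe equation in the Heisenberg group}, arXiv:2310.14048.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Estimates for the $\ov\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. \textbf{27} (1974), 429--522.

\bibitem{GL} N. Garofalo and E. Lanconelli, \emph{Existence and nonexistence results for semilinear equations on the Heisenberg group}, Indiana Univ. Math. J. \textbf{41} (1992), 71--98.

\bibitem{JL} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. \textbf{1} (1988), 1--13.

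\bibitem{KMPS} N. Korevaar, R. Mazzeo, F. Pacard and R. Schoen, \emph{Refined asymptotics for constant scalar curvature metrics with isolated singularities}, Invent. Math. \textbf{135} (1999), 233--272.

\bibitem{Lee} J. M. Lee, \emph{Pseudo-Einstein structures on CR manifolds}, Amer. J. Math. \textbf{110} (1988), 157--178.

\bibitem{Li} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.

\bibitem{LLM} J.-H. Li, Y.-L. Liu and X.-N. Ma, preprint (2026), as reported in~\cite{Li,QTW}.

\bibitem{YYLi} Y. Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part I}, J. Differential Equations \textbf{120} (1995), 319--410.

\bibitem{LZ} Y. Y. Li and L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. \textbf{90} (2003), 27--87.

\bibitem{Liu} C. Liu, \emph{CR Yamabe equation on the Heisenberg group via the method of moving spheres}, arXiv:2512.22458.

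\bibitem{QTW} J. Qiang, Z. Tang and H. Wang, \emph{The CR Nirenberg problem, Part I: blow-up analysis and compactness}, arXiv:2610.14797.

\bibitem{Riem} \emph{Rigidity for the critical $p$-Laplace equation on Riemannian manifolds}, arXiv:2612.13249.

\bibitem{SC} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992), no.~2, 27--38.

\bibitem{Ta} Y. Tashiro, \emph{Complete Riemannian manifolds and some vector fields}, Trans. Amer. Math. Soc. \textbf{117} (1965), 251--275.

\bibitem{W} X. Wang, \emph{On a remarkable formula of Jerison and Lee in CR geometry}, Math. Res. Lett. \textbf{22} (2015), 279--299.

\bibitem{Zh} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.

\end{thebibliography}

\end{document}
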